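\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\def\E{{\mathbb E}}
\def\P{{\mathbf P}}
\def\R{{\mathbf R}}
\def\C{{\mathbf C}}
\def\Z{{\mathbf Z}}
\def\car{{\mathbf 1}}
\newcommand{\trace}{\operatorname{trace}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\divergence}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\d}{\,\mathrm{d}}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Definition}{Definition}
\newtheorem{Remark}{Remark}
\newtheorem{Corollary}{Corollary}
\newtheorem{hyp}{Hypothesis}

\title[Eigenvalue statistics for randomly located impurities]{Simplicity and Poisson statistics of eigenvalues for Schr\"odinger operators with randomly located impurities}
\author{Claude}
\date{Autonomous unpublished manuscript}
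\keywords{Anderson localization, determinantal point processes, eigenvalue statistics, Poisson Hamiltonian, quasi-invariance, simple spectrum.}

\begin{document}

\begin{abstract}
An amorphous solid is modelled by a Schr\"odinger operator whose potential is a sum of identical bumps placed at the atoms of a point process. Such a model has no random coupling constant, and the usual approaches to eigenvalue statistics do not apply to it. We work in dimension $d\ge2$ with a repulsive analytic bump, for instance a Gaussian. We prove that almost surely all eigenvalues are simple, for Poisson, determinantal and permanental impurities. For Poisson impurities of any density, we deduce that the local eigenvalue statistics are Poissonian at almost every energy near the bottom of the spectrum. The proof consists in moving the atoms: a degeneracy of positive probability would survive the removal of all distant impurities, and a single impurity coming back from infinity would then destroy it.
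\end{abstract}
\maketitle

\section{Motivations}

The standard model for an electron in an amorphous medium is the operator
\begin{equation}\label{eq:H}
H_\xi=-\Delta+V_\xi,\qquad V_\xi(y)=\sum_{x\in\xi}u(y-x),
\end{equation}
on $L^2(\R^d)$, where $u$ is fixed and $\xi$ is a random configuration. When $\xi$ is a Poisson process, $H_\xi$ is called the Poisson Hamiltonian. Three properties are expected at low energy: the spectrum should be pure point, the eigenvalues should be simple, and the rescaled eigenvalues of a large sample should form a Poisson process. The first was established by Germinet, Hislop and Klein \cite{GHK} for compactly supported $u\ge0$, together with the finiteness of the multiplicities. As far as we know, the other two have not been proved for any $u$ when $d\ge2$.

Much more is known for other models. Poisson statistics were obtained by Molchanov \cite{Mol} in dimension one and by Minami \cite{Min} on the lattice, see also \cite{GKp}. Simplicity on the lattice is proved in \cite{Si94,KM}. The lattice arguments depend on random perturbations of rank one, as does the treatment of point interactions in \cite{HKK}. For higher rank, the general result is a compound Poisson limit \cite{HK}. In dimension one there are specific tools, which reach continuum models \cite{Klo} and Bernoulli potentials \cite{Han}. The result closest to ours is that of Dietlein and Elgart \cite{DE}. They prove simplicity and Poisson statistics at low energy for alloy-type operators on $\R^d$, by varying independent coupling constants whose single-site potentials cover the whole space. In \eqref{eq:H} only the positions are random. The operator is not monotone in them, and the low energy states live in holes where there is no impurity at all.

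We borrow our point of view from Camilier and Decreusefond \cite{CD}. In the tradition of Bismut, they study determinantal and permanental processes by displacing the atoms along a vector field, observing that the law remains absolutely continuous, and differentiating. We apply this procedure to eigenvalues, with three kinds of displacement. Translating one atom makes the energy generic. Sending atoms to infinity reduces the question of multiplicity to a scattering problem. Dilating the configuration shows that no eigenvalue is insensitive to the positions.

We assume that $u$ is analytic, exponentially decaying and nonincreasing along rays. Theorem \ref{thm:simple} states that almost surely every eigenvalue of $H_\xi$ is simple. It holds at all energies, uses neither localization nor independence, and covers the stationary determinantal and permanental processes. Theorem \ref{thm:poisson} states that the Poisson Hamiltonian, with periodic boundary conditions, has Poisson statistics of positive intensity at almost every energy of an interval $]0,E_0[$. The density is arbitrary, and $E_0$ can be taken as large as we wish at high density. Analyticity is used in an essential way, so compactly supported $u$ are not covered.

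No Minami estimate is proved or needed. Simplicity in infinite volume, combined with Lebesgue's differentiation theorem, turns out to be enough. The idea of examining multiplicities through a Birman--Schwinger operator at complex energies appears, for lattice models with random couplings, in the work of Naboko, Nichols and Stolz \cite{NNS}. Since $u$ has infinite range, we also have to prove localization. This is done with a rough Wegner bound and the multiscale scheme of \cite{vDK,GK}. An earlier regularity result for the density of states of repulsive Poisson potentials, at high energy, is due to Tip \cite{Tip}.

Section \ref{sec:prelim} contains the hypotheses and the classical results that we use. Simplicity is proved in Section \ref{sec:simple}. In Section \ref{sec:stat}, we turn to the Poisson Hamiltonian and prove localization, then the Poisson limit.

\section{Preliminaries}\label{sec:prelim}

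Throughout, $d\ge2$. We write $B_R$ for the ball of radius $R$ centered at the origin, $\Lambda_r(x)$ for the cube $x+]-r,r[^d$, $\Lambda_r=\Lambda_r(0)$, and $\chi_x$ for the indicator function of $x+[0,1[^d$. The norm of $L^2(S)$ is $\|\cdot\|_S$. The constants $c$ and $C$ may change from one occurrence to the next.

\subsection{Point processes}

\begin{Definition}
A configuration $\xi\subset\R^d$ is admissible if it is infinite and if there is a constant $C_\xi$ such that $|\xi\cap\Lambda_1(y)|\le C_\xi\log(2+|y|)$ for all $y$.
\end{Definition}

\begin{hyp}\label{hyp:process}
The point process $\xi$ is almost surely admissible. For every $R$, given $\xi\setminus B_R$ and $n=|\xi\cap B_R|$, the law of the atoms in $B_R$ is absolutely continuous with respect to the Lebesgue measure of $B_R^n$.
\end{hyp}

The second condition is the only part of quasi-invariance that we need in Section \ref{sec:simple}. It is clear for a Poisson process with absolutely continuous intensity, and it is preserved by mixtures and by finite independent superpositions. It holds for a determinantal process with a Hermitian kernel on $L^2(\R^d)$, because the conditional law in a ball is again determinantal \cite{BQS}. It therefore holds for the $\alpha$-determinantal and $\alpha$-permanental processes of \cite{CD}, which are superpositions of determinantal or Cox processes. When these processes are stationary and nontrivial, the number of atoms in a unit cube has an exponential moment, and admissibility follows from the Borel--Cantelli lemma.

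Some events below are defined by existential quantifiers. They are Souslin sets, hence universally measurable.

\subsection{Schr\"odinger operators}

\begin{hyp}\label{hyp:u}
The function $u:\R^d\to[0,\infty[$ is not identically zero and satisfies the following conditions.
\begin{enumerate}[i)]
\item For some $a>0$, $u$ extends holomorphically to $\{y\in\C^d,\ |\Im y|<a\}$, where $|u(y)|\le Ce^{-a|\Re y|}$.
\item For every $y\in\R^d$, $y\cdot\nabla u(y)\le0$.
\end{enumerate}
\end{hyp}

Examples are $e^{-|y|^2}$ and $1/\cosh|y|$, with any height and any width. No symmetry is required. By Cauchy's estimates, $|\nabla u(y)|\le Ce^{-a|y|}$. Moreover $u>0$ everywhere: otherwise $u$ would vanish on a half-line contained in a ray, hence at the origin, where it is maximal. Hypothesis \ref{hyp:u} is assumed in the rest of the paper.

Let $H=-\Delta+V$, with $V\ge0$ continuous, act on $\R^d$, on a cube with Dirichlet conditions, or on a torus of side at least $1$. Let $(\psi_n)$ be an orthonormal basis of the range of $\car_{[0,b]}(H)$. Then
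\begin{equation}\label{eq:local}
\sum_n|\psi_n(y)|^2\le C,\qquad \sum_n\|\chi_x\nabla\psi_n\|^2\le C,
\end{equation}
where $C$ depends only on $b$ and $d$. The first bound holds because $e^{-H}$ is dominated by the free heat kernel. The second follows from the first and from the identity, valid for a real Lipschitz cutoff $\omega$,
\begin{equation}\label{eq:ims}
\int|\nabla(\omega\psi)|^2+V|\omega\psi|^2=\Re\langle\omega^2\psi,(-\Delta+V)\psi\rangle+\|\psi\nabla\omega\|^2 .
\end{equation}

\subsection{Boundary values}

Set $w(y)=e^{-a|y|/2}$. For a configuration $\eta$ with $V_\eta$ continuous and for $\Im z>0$, we consider the compact operator
\begin{equation*}
A_\eta(z)=w\,(H_\eta-z)^{-1}w .
\end{equation*}
It is symmetric for the bilinear pairing $(f,g)=\int fg$. For $R\ge1$,
\begin{equation}\label{eq:cont}
\|A_\eta(z)-A_\zeta(z)\|\le C_z\Bigl(\sup_{B_R}|V_\eta-V_\zeta|+\frac1R\Bigr).
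\end{equation}
Indeed, let $G$ and $G'$ be the resolvents of $H_\eta$ and $H_\zeta$, and let $\omega$ be a smooth cutoff between $B_{R/2}$ and $B_R$. Then
\begin{equation*}
\omega G'-G\omega=G\bigl(\omega(V_\eta-V_\zeta)-2\nabla\omega\cdot\nabla-\Delta\omega\bigr)G',
\end{equation*}
while $\|\nabla G'\|\le C_z$ and $w(1-\omega)\le C/R$.

\begin{Theorem}[See \protect{\cite[Section 6.1]{Yaf}}]\label{thm:bv}
Let $H$ be self-adjoint and let $S$ be Hilbert--Schmidt. At almost every point of $\R$, the function $S(H-z)^{-1}S^*$ has a nontangential limit in Hilbert--Schmidt norm.
\end{Theorem}

By \eqref{eq:local}, $w\car_{[0,b]}(H_\eta)$ is Hilbert--Schmidt, and the spectrum above $b$ gives a contribution to $A_\eta$ which is holomorphic near $]-\infty,b[$. Hence the nontangential limit $A_\eta(E+i0)$ exists in norm for almost every $E$.

We use the Luzin--Privalov theorem in its local form, which is what the usual proof gives.

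\begin{Theorem}[See \protect{\cite[Section III.D]{Koo}}]\label{thm:privalov}
Let $S\subset\R$ have positive measure. Let $\Phi$ be holomorphic on an open set which contains, for each $E\in S$, a triangle $\{|\Re z-E|<\Im z<h_E\}$. If $\Phi(z)\to0$ as $z\to E$ in each of these triangles, then $\Phi$ vanishes identically on one of them.
\end{Theorem}

Finally, we recall the Schur complement. Let $T_0$ be a Fredholm operator of index zero whose kernel has dimension $m$. For $T$ near $T_0$, there is an $m\times m$ matrix $M(T)$, holomorphic in $T$, with $\dim\ker M(T)=\dim\ker T$. We have $M(T_0)=0$, and the differential of $M$ at $T_0$ is the compression of the increment of $T$ from the kernel of $T_0$ to its cokernel.

\section{Simplicity of the eigenvalues}\label{sec:simple}

\subsection{Forces}

For a real eigenfunction $\psi$ of $H_\xi$ and an atom $x\in\xi$, the force on $x$ is
\begin{equation*}
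F_x(\psi)=\int\nabla u(y-x)\,\psi(y)^2\d y .
\end{equation*}
Differentiating along the dilation field gives the following form of the virial theorem.

\begin{Lemma}\label{lem:virial}
Let $\xi$ be admissible and let $\psi\ne0$ be a real eigenfunction of $H_\xi$. Then $F_x(\psi)\ne0$ for some $x\in\xi$.
\end{Lemma}

\begin{proof}
Let $v$ be a smooth vector field with compact support. We multiply the eigenvalue equation by $2v\cdot\nabla\psi+(\divergence v)\psi$ and integrate by parts:
\begin{equation}\label{eq:virial}
\int 2\sum_{i,j}\partial_iv_j\,\partial_i\psi\,\partial_j\psi-\frac12(\Delta\divergence v)\psi^2=\int (v\cdot\nabla V_\xi)\,\psi^2 .
\end{equation}
If all the forces vanish, the right-hand side equals $\int U\psi^2$, where
\begin{equation*}
U(y)=\sum_{x\in\xi}\bigl(v(y)-v(x)\bigr)\cdot\nabla u(y-x).
\end{equation*}
Take $v(y)=y\,\omega(y/R)$, with $\omega=1$ on $B_2$ and $\omega=0$ outside $B_3$. The Lipschitz constant of $v$ does not depend on $R$, and the left-hand side of \eqref{eq:virial} tends to $2\|\nabla\psi\|^2$ as $R\to\infty$.

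For $|y|\le R$, the terms of $U$ with $x\in B_{2R}$ are nonpositive by Hypothesis \ref{hyp:u}, and the others add up to $o(1)$, uniformly in $y$. For $|y|\ge4R$, only the atoms of $B_{3R}$ contribute, and again $U=o(1)$. In between, $U\le C\log R$. Thus
\begin{equation*}
2\|\nabla\psi\|^2\le o(1)+C\log R\ \|\psi\|^2_{B_{4R}\setminus B_R}.
\end{equation*}
Along $R=4^n$, the numbers $\|\psi\|^2_{B_{4R}\setminus B_R}$ are summable, so the lower limit of the right-hand side is zero. This forces $\psi=0$.
\end{proof}

We now single out one impurity and move it along a line. We fix a unit vector $e$ and set
\begin{equation*}
u_t=u(\cdot-te),\qquad q_t=u_t/w^2 .
\end{equation*}
Both are holomorphic functions of $t$ in the strip $|\Im t|<a$, with values in $L^\infty(\R^d)$.

\begin{Lemma}\label{lem:average}
Let $\eta$ be admissible and let $Z\subset\R$ be Lebesgue negligible. For almost every $t\in\R$, every real eigenfunction $\psi$ of $H_\eta+u_t$ with eigenvalue in $Z$ satisfies $\int(\partial_tu_t)\psi^2=0$.
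\end{Lemma}

\begin{proof}
Let $S\subset\R\times Z\times L^2$ be the set of triples $(t,E,\psi)$ such that $\psi$ is a normalized real eigenfunction of $H_\eta+u_t$ with eigenvalue $E$ and $\int(\partial_tu_t)\psi^2\ne0$. Two elements of $S$ satisfy
\begin{equation*}
(E'-E)(\psi,\psi')=(\psi,(u_{t'}-u_t)\psi').
\end{equation*}
Hence each point of $S$ has a neighborhood in $S$ on which $|t'-t|\le C|E'-E|$. There, $t$ is a Lipschitz function of $E\in Z$, so it takes a negligible set of values. By separability, countably many such neighborhoods cover $S$.
\end{proof}

\subsection{A distant impurity}

In this subsection, $z=\kappa^2$ with $\Re\kappa>0$ and $0<\Im\kappa<a/2$. We set $G_0=(-\Delta-z)^{-1}$, $v=\sqrt u$ and, for $\theta$ in the unit sphere,
\begin{equation*}
\beta(\theta,\kappa)=\bigl(ve^{i\kappa\theta\cdot y},\,(1+vG_0v)^{-1}ve^{i\kappa\theta\cdot y}\bigr).
\end{equation*}
This is the backscattering amplitude of one impurity. The inverse exists because $z\notin\spec(-\Delta+u)$. The formula defines a function which is real-analytic in $\theta$ and holomorphic in the whole strip $0<\Im\kappa<a/2$. It is positive for purely imaginary $\kappa$, since then $vG_0v\ge0$. We can therefore fix a countable dense subset $\mathcal D$ of the region of energies $z$ described above, such that $\beta(\cdot,\kappa)\not\equiv0$ whenever $z\in\mathcal D$.

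An impurity is a perturbation of infinite rank. The next lemma shows that, seen across a large empty region, it has rank one to leading order.

\begin{Lemma}\label{lem:far}
Let $\zeta$ be a finite configuration and let
\begin{equation*}
p_\theta=\bigl(1-A_\zeta(z)V_\zeta w^{-2}\bigr)\bigl(we^{-i\kappa\theta\cdot y}\bigr).
\end{equation*}
There are nonzero numbers $\gamma_s\to0$ such that, in operator norm, as $s\to+\infty$,
\begin{equation*}
A_{\zeta\cup\{s\theta\}}(z)-A_\zeta(z)=-\gamma_s^2\Bigl(\beta(\theta,\kappa)\,(p_\theta,\cdot)\,p_\theta+o(1)\Bigr).
\end{equation*}
\end{Lemma}

\begin{proof}
Let $G=(H_\zeta-z)^{-1}$ and $v_s=v(\cdot-s\theta)$. By the resolvent identity, the left-hand side is
\begin{equation}\label{eq:T}
-wGv_s\,(1+v_sGv_s)^{-1}\,v_sGw,
\end{equation}
and $v_sGw=v_sG_0w\,(1-V_\zeta w^{-2}A_\zeta(z))$.

The convolution kernel of $G_0$ is integrable and is equivalent to $\gamma_{|y|}$ at infinity, where $\gamma_s=c_\kappa e^{i\kappa s}s^{-(d-1)/2}$ and $c_\kappa\ne0$. After a translation of the first variable, the kernel of $\gamma_s^{-1}v_sG_0w$ is
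\begin{equation*}
\gamma_s^{-1}v(y)\,G_0(y+s\theta-y')\,w(y').
\end{equation*}
It converges locally uniformly to $v(y)e^{i\kappa\theta\cdot y}\,e^{-i\kappa\theta\cdot y'}w(y')$. Fix $a'\in\,]\Im\kappa,a/2[$. For $s\ge1$, the kernel is bounded by
\begin{equation*}
C\,w(y)w(y')\,e^{a'|y-y'|}\bigl(1+|G_0(y+s\theta-y')|\bigr).
\end{equation*}
By the Schur test, the part $|y|+|y'|\ge R$ has small norm for large $R$, uniformly in $s$. The convergence thus holds in operator norm.

In particular, $v_s(G-G_0)v_s=-v_sG_0V_\zeta Gv_s$ tends to zero. After translation, the middle factor of \eqref{eq:T} therefore converges to $(1+vG_0v)^{-1}$. The first factor is the transpose of the last one, and the result follows.
\end{proof}

We must also know that a solution is visible from infinity. This is a variant of Rellich's uniqueness theorem. The estimate \eqref{eq:carleman} below is of the same kind as that of Sylvester and Uhlmann \cite{SU}.

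\begin{Lemma}\label{lem:rellich}
Let $W$ be a complex potential with $|W(y)|\le Ce^{-a|y|}$, and let $\Psi\in H^2(\R^d)$ solve $(-\Delta+W-z)\Psi=0$. If $\int e^{-i\kappa\theta\cdot y}W\Psi\d y=0$ for every unit vector $\theta$, then $\Psi=0$.
\end{Lemma}

\begin{proof}
Write $y=(y_1,y')$ and $g=-W\Psi$. A tilde denotes the Fourier transform in $y'$, with dual variable $k\in\R^{d-1}$. Let $\mu(k)=\sqrt{z-k\cdot k}$ with $\Im\mu>0$. Then $\mu(0)=\kappa$, $\Im\mu$ increases with $|k|$, and
\begin{equation}\label{eq:1d}
\tilde\Psi(y_1,k)=\int\frac{i}{2\mu}\,e^{i\mu|y_1-s|}\,\tilde g(s,k)\d s .
\end{equation}
Set $m(\tau)=\sup_{y_1}e^{\tau y_1}\|\Psi(y_1,\cdot)\|_{L^2(\R^{d-1})}$. By the trace theorem, $m(0)$ is finite.

Let $\tau\ge a/2$ be such that $m(\tau-a/2)<\infty$. The decay of $W$ implies that $e^{\sigma y_1+a|y|/8}g$ is integrable for $0\le\sigma\le\tau$. Hence
\begin{equation*}
h(k)=\int e^{-i\mu(k)s}\,\tilde g(s,k)\d s
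\end{equation*}
is real-analytic on the ball $\{\Im\mu<\tau\}$ and extends holomorphically near $k=0$. By assumption, this extension vanishes at $k=\kappa\theta'$ for all small real $\theta'$. So $h=0$ on the whole ball.

For $k$ in this ball, we subtract $\frac{i}{2\mu}e^{i\mu y_1}h(k)$ from \eqref{eq:1d}. The kernel becomes $-\car_{\{\sigma>0\}}\sin(\mu\sigma)/\mu$, with $\sigma=s-y_1$. Distinguishing whether $\Im\mu\le\tau/2$ or not, we get, for $\sigma>0$,
\begin{equation*}
e^{-\tau\sigma}\Bigl|\frac{\sin\mu\sigma}{\mu}\Bigr|\le e^{-(\tau-\Im\mu)\sigma}\min\Bigl(\sigma,\frac1{|\mu|}\Bigr)\le\frac2\tau .
\end{equation*}
For $\Im\mu\ge\tau$, the original kernel multiplied by $e^{\tau(y_1-s)}$ is bounded by $1/(2\tau)$. Plancherel's theorem and Minkowski's inequality give
\begin{equation}\label{eq:carleman}
m(\tau)\le\frac2\tau\int e^{\tau s}\|g(s,\cdot)\|_{L^2(\R^{d-1})}\d s<\infty .
\end{equation}
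By induction, \eqref{eq:carleman} holds for all positive multiples $\tau$ of $a/2$. It implies $m(\tau)\le C\tau^{-1}m(\tau)$ with $C$ independent of $\tau$, so $m(\tau)=0$ for large $\tau$.
\end{proof}

\subsection{Complex energies}

Let $\mathcal U$ be the open set of compact operators $A$ such that $1+Aq_0$ is invertible. A pair $(A,t)$ is said to be degenerate if $\dim\ker(1+Aq_t)\ge2$. We first show that degeneracy for some $t$ is, locally, an analytic condition on $A$.

\begin{Lemma}\label{lem:charts}
There is a countable family of triples $(\mathcal B,D,\Phi)$, where $\mathcal B\subset\mathcal U$ is an open ball, $D$ is an open disc with closure in $\{|\Im t|<a\}$, and $\Phi$ is a holomorphic map from $\mathcal B$ into a finite dimensional space, with the following properties.
\begin{enumerate}[a)]
\item The sets $\mathcal B\times D$ cover the degenerate pairs of $\mathcal U\times\R$.
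\item For $A\in\mathcal B$ and $t\in\partial D$, the operator $1+Aq_t$ is invertible.
\item For $A\in\mathcal B$, $\Phi(A)=0$ if and only if $(A,t)$ is degenerate for some $t\in D$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $(A_0,t_0)\in\mathcal U\times\R$ be degenerate, with a kernel of dimension $m$. By the analytic Fredholm theorem, $t_0$ is isolated among the points where $1+A_0q_t$ is not invertible. Choose $D\ni t_0$, then $\mathcal B\ni A_0$, so small that b) holds and that the Schur complement $M(A,t)$ of $1+Aq_t$ is defined for $A\in\mathcal B$ and $t$ near $\overline D$.

The function $\det M(A,\cdot)$ has a constant number of zeros $t_1(A),\dots,t_p(A)$ in $D$, counted with multiplicity. Let $g_\alpha$ be the minors of order $m-1$ of $M$, and let $\Phi(A)$ be the polynomial
\begin{equation*}
\prod_{i=1}^p\ \sum_\alpha X_\alpha\,g_\alpha\bigl(A,t_i(A)\bigr)
\end{equation*}
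in the indeterminates $X_\alpha$. The power sums of the $p$ factors are contour integrals over $\partial D$, so $\Phi$ is holomorphic. The product is the zero polynomial exactly when all the minors vanish at one of the $t_i(A)$, which is c). Since $\mathcal U\times\R$ is separable, a countable subfamily satisfies a).
\end{proof}

The next lemma is the central step.

\begin{Lemma}\label{lem:key}
Let $(\mathcal B,D,\Phi)$ be one of these triples and let $z\in\mathcal D$. Let $\eta$ be an admissible configuration with $A_\eta(z)\in\mathcal B$. Then there are finitely many atoms of $\eta$ such that $\Phi(A_\eta(z))$, as a function of their positions, does not vanish identically near their actual positions.
\end{Lemma}

\begin{proof}
We omit $z$ from the notation and assume that the conclusion fails.

\emph{Step 1: removing the distant atoms.} Call an atom $x\in\eta$ distant if $|x|>R$, and set $O_x=\{y,\ |y|>|x|-1\}$. Consider the configurations obtained from $\eta$ by deleting each distant atom $x$ or placing it anywhere in $O_x$. As $R\to\infty$, their potentials converge to $V_\eta$ on any fixed ball, uniformly over all these choices. By \eqref{eq:cont}, we can fix $R$ so that the corresponding operators $A$ all lie in $\mathcal B$.

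When finitely many distant atoms move, $\Phi(A)$ is a real-analytic function on a product of sets $O_x$. This product is connected because $d\ge2$, so the function is identically zero. We now send some of these atoms to infinity, and then let the set of deleted atoms increase. By \eqref{eq:cont}, we get $\Phi(A_\zeta)=0$ for every $\zeta$ in the class $\mathcal C$ of those configurations described above which are finite. Since $\eta$ is infinite, if $\zeta\in\mathcal C$ then $\zeta\cup\{y\}\in\mathcal C$ for all large $|y|$.

\emph{Step 2: a minimal configuration.} Choose $\zeta\in\mathcal C$ which minimizes
\begin{equation*}
m=\max_{t\in D}\ \dim\ker(1+A_\zeta q_t).
\end{equation*}
By Lemma \ref{lem:charts}, $m\ge2$, and the maximum is attained at finitely many points. Let $t_0$ be one of them and let $K$ be the corresponding kernel. The transposed operator $1+q_{t_0}A_\zeta$ has kernel $q_{t_0}K$. We may thus view the Schur complement $M(A,t)$ near $(A_\zeta,t_0)$ as a bilinear form on $K$. Its differential with respect to $A$ at that point is
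\begin{equation}\label{eq:dM}
\delta M(\varphi,\varphi')=(q_{t_0}\varphi',\ \delta A\ q_{t_0}\varphi).
\end{equation}
Since $1+A_\zeta q_t$ is invertible in a punctured neighborhood of $t_0$, there are $p\ge1$ and a form $M_*\ne0$ such that
\begin{equation*}
M(A_\zeta,t)=(t-t_0)^p\,(M_*+o(1)).
\end{equation*}
If $M_*$ has rank one, we choose $\varphi_*\ne0$ with $M_*(\varphi_*,\cdot)=0$, which is possible since $m\ge2$. Otherwise, $\varphi_*$ is any nonzero element of $K$.

\emph{Step 3: choice of a direction.} For $\varphi\in K$, let $f_\theta(\varphi)=(p_\theta,q_{t_0}\varphi)$. The function $\Psi=-(H_\zeta-z)^{-1}wq_{t_0}\varphi$ satisfies $w\Psi=\varphi$ and $(H_\zeta+u_{t_0}-z)\Psi=0$. Moreover,
\begin{equation*}
f_\theta(\varphi)=\bigl(we^{-i\kappa\theta\cdot y},\ q_{t_0}\varphi+V_\zeta w^{-2}\varphi\bigr)=\int e^{-i\kappa\theta\cdot y}\,(V_\zeta+u_{t_0})\Psi\d y .
\end{equation*}
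By Lemma \ref{lem:rellich}, the real-analytic function $\theta\mapsto f_\theta(\varphi_*)$ is not identically zero. The sphere being connected, we can fix $\theta$ such that $\beta(\theta,\kappa)\ne0$ and $f_\theta(\varphi_*)\ne0$ for each of the finitely many points $t_0$.

\emph{Step 4: one impurity comes back.} Let $A_s=A_{\zeta\cup\{s\theta\}}$. By minimality, for large $s$ there is $t_s\in D$ with $\dim\ker(1+A_sq_{t_s})\ge m$. Along a subsequence, $t_s$ converges. By Lemma \ref{lem:charts} b) and the upper semicontinuity of the dimension of the kernel, its limit is one of the points $t_0$ of Step 2. The Schur complement has size $m$, so $M(A_s,t_s)=0$. According to Lemma \ref{lem:far} and \eqref{eq:dM}, this reads
\begin{equation*}
(t_s-t_0)^p\,(M_*+o(1))=\gamma_s^2\,\beta(\theta,\kappa)\,\bigl(f_\theta\otimes f_\theta+o(1)\bigr).
\end{equation*}
Both $M_*$ and $f_\theta\otimes f_\theta$ are nonzero, hence they are proportional. So $M_*$ has rank one, and then $f_\theta(\varphi_*)=0$. This contradicts the choice of $\theta$.
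\end{proof}

We can now come back to the real axis.

\begin{Theorem}\label{thm:simple}
Let $d\ge2$ and assume Hypotheses \ref{hyp:process} and \ref{hyp:u}. Almost surely, every eigenvalue of $H_\xi$ is simple. Moreover, if $Z_0\subset\R$ is a fixed Lebesgue negligible set, then almost surely $H_\xi$ has no eigenvalue in $Z_0$.
\end{Theorem}

\begin{proof}
Let $e$ be a vector of the canonical basis. For $x\in\xi$, write $x=x'+te$ with $x'\perp e$, and let $\eta=(\xi\setminus\{x\})-x'$. Then $H_\xi$ is a translate of $H_\eta+u_t$, and $\eta$ does not depend on $t$.

We first claim that almost surely, for every $x\in\xi$, every $z\in\mathcal D$ and every triple of Lemma \ref{lem:charts},
\begin{equation}\label{eq:generic}
A_\eta(z)\in\mathcal B\ \Longrightarrow\ \Phi(A_\eta(z))\ne0 .
\end{equation}
Fix an integer $R$, the configuration outside $B_R$, the number of atoms in $B_R$ and the position of one of them, $x$. As a function of the other atoms of $B_R$, $\Phi(A_\eta(z))$ is real-analytic on the open set where it is defined. The zeros of such a function which are not interior to its zero set form a negligible set. By Hypothesis \ref{hyp:process}, almost surely and for all $R$, the configuration is not such a zero. By Lemma \ref{lem:key}, it is not an interior zero when $R$ is large. This proves \eqref{eq:generic}.

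Let $Z(\eta)$ be the set of energies which are a multiple eigenvalue of $H_\eta+u_s$ for some $s\in\R$. We show that \eqref{eq:generic} makes $Z(\eta)$ negligible. Almost every $E>0$ is not an eigenvalue of $H_\eta$ and is such that the limits $A=A_\eta(E+i0)$ and $A'=w(H_\eta+u_0-E-i0)^{-1}w$ exist. By the resolvent identity, $1-A'q_0$ is then the inverse of $1+Aq_0$, so $A\in\mathcal U$. If $(H_\eta+u_s)\psi=E\psi$, then
\begin{equation*}
\bigl(1+A_\eta(E+i\delta)q_s\bigr)w\psi=-i\delta\,w(H_\eta-E-i\delta)^{-1}\psi\xrightarrow[\delta\to0]{}0 .
\end{equation*}
Thus, for such an $E$ in $Z(\eta)$, some pair $(A,s)$ is degenerate, and $A\in\mathcal B$, $\Phi(A)=0$ for one of the triples. If $Z(\eta)$ were not negligible, this would happen for a single triple on a set of energies of positive measure. By Theorem \ref{thm:privalov}, applied to a linear form in $\Phi$ which vanishes at none of the countably many nonzero vectors in \eqref{eq:generic}, that form would vanish at $\Phi(A_\eta(z))$ on a whole triangle with vertex in $]0,\infty[$. Such a triangle meets $\mathcal D$, a contradiction.

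Now fix $x'$ and the atoms other than $x$, so that only $t$ varies. Whenever $Z(\eta)$ is negligible, Lemma \ref{lem:average} applies to $Z(\eta)\cup Z_0$. By Fubini's theorem and Hypothesis \ref{hyp:process}, the following holds almost surely: if $\psi$ is a real eigenfunction of $H_\xi$ whose eigenvalue is multiple or belongs to $Z_0$, then $e\cdot F_x(\psi)=0$ for all $x\in\xi$. This is true for the $d$ choices of $e$, so Lemma \ref{lem:virial} shows that there is no such eigenfunction.
\end{proof}

\section{Local eigenvalue statistics}\label{sec:stat}

From now on, $\xi$ is a Poisson process of constant intensity $\rho>0$. The density of states is the measure
\begin{equation*}
N(Z)=\E\bigl[\trace(\chi_0\car_Z(H_\xi)\chi_0)\bigr].
\end{equation*}
It is the vague limit of the mean eigenvalue counting measures per unit volume of large Dirichlet cubes \cite{PF}. We write $N(\lambda)$ for $N([0,\lambda])$, and $n(\lambda)$ for its derivative, which exists almost everywhere. Since $\xi$ has arbitrarily large holes, $N(\lambda)>0$ for every $\lambda>0$.

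\subsection{Dilations}

The image of a Poisson process under a dilation is a Poisson process of explicit intensity. We draw two consequences from this. Fix $b\ge1$. In Lemmas \ref{lem:wegner} and \ref{lem:msa}, the constants depend only on $d$, $u$ and $b$. We denote by $H_{x,r,\ell}$ the operator $-\Delta+V_{\xi\cap\Lambda_{4r}(x)}$ on $\Lambda_\ell(x)$, with Dirichlet conditions.

\begin{Lemma}\label{lem:wegner}
Let $r\ge\max(1,\rho)$ and let $J\subset[r,2r]$ be an interval of length one. For $E\le b+1$ and $\delta>0$,
\begin{equation*}
\P\bigl(\dist(E,\spec H_{x,r,\ell})<\delta\ \text{ for all }\ell\in J\bigr)\le C\delta\,r^{2d+3}.
\end{equation*}
\end{Lemma}

\begin{proof}
We may assume that $x=0$ and that $s=1+16\delta r^2\le2$. Let $\zeta=\xi\cap\Lambda_{4r}$, and let $\lambda_j(\zeta,\ell)$ be the Dirichlet eigenvalues of $H_\zeta$ on $\Lambda_\ell$. After rescaling, $H_{s\zeta}$ on $\Lambda_{s\ell}$ becomes $-s^{-2}\Delta+\sum_{x\in\zeta}u(s(y-x))$ on $\Lambda_\ell$. We have $u(sy)\le u(y)$, and $-\Delta\ge\ell^{-2}$ on $\Lambda_\ell$. Hence, for $\ell\in J$,
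\begin{equation*}
\lambda_j(s\zeta,s\ell)\le\lambda_j(\zeta,\ell)-(1-s^{-2})\ell^{-2}\le\lambda_j(\zeta,\ell)-2\delta .
\end{equation*}
The total variation distance between the laws of $\zeta$ and $s\zeta$ is at most the $L^1$ distance between their intensities, which is at most $C(s-1)r^{d+1}$. For $\ell\le4r$, there are at most $Cr^d$ eigenvalues below $b+2$. If $m(E,\ell)$ is the mean number of $j$ with $\lambda_j(\zeta,\ell)\le E$, we obtain
\begin{equation*}
m(E+\delta,\ell)\le m(E-\delta,s\ell)+C(s-1)r^{2d+1}.
\end{equation*}
By a change of variable,
\begin{equation*}
\int_Jm(E-\delta,s\ell)\d\ell\le\int_Jm(E-\delta,\ell)\d\ell+C(s-1)r^{d+1}.
\end{equation*}
The probability to be estimated is at most $\int_J\bigl(m(E+\delta,\ell)-m(E-\delta,\ell)\bigr)\d\ell$, which gives the result.
\end{proof}

\begin{Lemma}\label{lem:positive}
For almost every $\lambda>0$, we have $n(\lambda)>0$.
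\end{Lemma}

\begin{proof}
For $1\le s\le2$, let $H^s=-s^{-2}\Delta+\sum_{x\in\xi}u(s(y-x))$, with density of states $N_s$. This operator is a rescaling of $H_{s\xi}$, and $s\xi$ has the law of a thinning of $\xi$. Thus $N_s(\lambda)\ge s^dN(\lambda)$. Moreover,
\begin{equation*}
0\le-\partial_sH^s\le2H^s+W,\qquad\text{where } W(y)=C\sum_{x\in\xi}e^{-a|y-x|/2}.
\end{equation*}
Let $f$ be continuous, supported in $[0,b]$, with $0\le f\le1$, and let $F(\lambda)=\int_\lambda^\infty f$. On a Dirichlet cube $\Lambda$, first order perturbation theory and \eqref{eq:local} give, for every $h>0$,
\begin{equation*}
\partial_s\trace F(H^s)\le(2b+h)\trace f(H^s)+C\int_\Lambda(W-h)_+ .
\end{equation*}
We integrate in $s$, take the expectation and pass to the limit per unit volume:
\begin{equation*}
\int f(\lambda)\bigl(N_s(\lambda)-N(\lambda)\bigr)\d\lambda\le\int_1^s\Bigl((2b+h)\int f\d N_\sigma+C\,\E[(W(0)-h)_+]\Bigr)\d\sigma .
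\end{equation*}
As $b$ is arbitrary, this shows first that $N_s\to N$ vaguely when $s\to1$. Dividing by $s-1$, we then get
\begin{equation*}
d\int f(\lambda)N(\lambda)\d\lambda\le(2b+h)\int f\d N+C\,\E[(W(0)-h)_+].
\end{equation*}
By approximation, this remains true for $f=\car_Z$, where $Z\subset\,]0,b[$ is a Borel set. If $N(Z)=0$, we let $h\to\infty$ and find that $Z$ is Lebesgue negligible. It remains to take for $Z$ the set where $n$ vanishes, minus a negligible set carrying the singular part of $N$.
\end{proof}

\subsection{Localization}

For a large $r_0\ge\rho$, we define
\begin{equation*}
r_k=200^kr_0,\qquad \varepsilon_0=r_0^{-20(3d+4)},\qquad\varepsilon_{k+1}=\varepsilon_k^{3/2},
\end{equation*}
and $V_{x,k}=V_{\xi\cap\Lambda_{4r_k}(x)}$. Note that $\varepsilon_k$ decays faster than any power of $r_k$, and that $r_{k+1}^{3d+3}\le\varepsilon_k^{-1/20}$ for all $k$.

\begin{Definition}
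A point $x$ is $(k,z)$-good if every $\psi\in H^2(\Lambda_{3r_k}(x))$ satisfies
\begin{equation*}
\|\psi\|_{\Lambda_{r_k}(x)}\le\varepsilon_k\|\psi\|_{\Lambda_{3r_k}(x)}+\varepsilon_k^{-1}\|(-\Delta+V_{x,k}-z)\psi\|_{\Lambda_{3r_k}(x)} .
\end{equation*}
Otherwise it is $(k,z)$-bad. It is $k$-screened if $V_\xi-V_{x,k}\le\varepsilon_k^2$ on $\Lambda_{3r_k}(x)$. Two points $x$ and $x'$ are $k$-separated if $|x-x'|_\infty\ge8r_k$.
\end{Definition}

The potentials $V_{x,k}$ attached to pairwise $k$-separated points are independent. By Markov's inequality, for large $r_0$ and all $k$,
\begin{equation}\label{eq:screen}
\P(x\text{ is not $k$-screened})\le C\varepsilon_k^{-2}\,r_k^{d+1}e^{-ar_k/2}\le\varepsilon_k .
\end{equation}

\begin{Lemma}\label{lem:msa}
There are $E_0\in\,]0,b]$ and $r_0$ with the following property. Let $\mathcal R=\{z,\ 0\le\Re z\le E_0,\ |\Im z|\le1\}$. For all $k$ and all $k$-separated $x$ and $x'$,
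\begin{equation}\label{eq:msa}
\P\bigl(x\text{ and }x'\text{ are both $(k,z)$-bad for some }z\in\mathcal R\bigr)\le\varepsilon_k^{1/10}.
\end{equation}
If $\rho$ is large enough, one can take $E_0=b$.
\end{Lemma}

\begin{proof}
\emph{The initial scale.} Write $r=r_0$. We check that, with probability at least $1-\varepsilon_0$,
\begin{equation}\label{eq:initial}
H_{0,r,3r}\ge E_0+3/r .
\end{equation}
For a given $\rho$, take $r$ large and $E_0=1/r$. Divide $\Lambda_{3r}$ into cubes $Q$ whose side $h$ is of order $r^{1/(d+3)}$. They all contain an atom, except with probability $Cr^de^{-\rho h^d}$. In that case $V_{0,0}\ge c$ on a unit subcube of each $Q$, and Poincar\'e's inequality gives $\|\psi\|_Q^2\le Ch^{d+2}\int_Q(|\nabla\psi|^2+V_{0,0}|\psi|^2)$. This implies \eqref{eq:initial}. For large $\rho$, take instead $r=\rho$ and $E_0=b$. Then $V_{0,0}\ge c\rho$ on $\Lambda_{3r}$, except with probability $Cr^de^{-c\rho}$.

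Assume \eqref{eq:initial}, let $z\in\mathcal R$ and $g=(-\Delta+V_{0,0}-z)\psi$. Let $\omega$ be the product of $\exp(-r^{-1/2}\dist(\cdot,\Lambda_r))$ and of a cutoff between $\Lambda_{2r}$ and $\Lambda_{3r}$. Then $|\nabla\omega|^2\le2\omega^2/r+Ce^{-2\sqrt r}$, and \eqref{eq:ims} yields
\begin{equation*}
r^{-1}\|\omega\psi\|^2\le\|\omega\psi\|\,\|g\|_{\Lambda_{3r}}+Ce^{-2\sqrt r}\|\psi\|_{\Lambda_{3r}}^2 .
\end{equation*}
So the origin is $(0,z)$-good for all $z\in\mathcal R$, which proves \eqref{eq:msa} for $k=0$.

\emph{The induction step.} Write $r=r_k$, $R=r_{k+1}$ and $\varepsilon=\varepsilon_k$. For $1\le i\le4$, let $\ell_i=R+40ir$. We say that $x$ is $z$-resonant if, for some $i$,
\begin{equation*}
\dist(z,\spec H_{x,R,\ell})<\varepsilon^{1/4}\quad\text{for all }\ell\in[\ell_i,\ell_i+1].
\end{equation*}
Let $\Gamma_x=(x+r\Z^d)\cap\Lambda_{2R}(x)$, a set of bounded cardinality. We claim that $x$ is $(k+1,z)$-good under the following three conditions: $x$ is not $z$-resonant, all the points of $\Gamma_x$ are $k$-screened, and $\Gamma_x$ does not contain four pairwise $k$-separated $(k,z)$-bad points.

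Take $x=0$. The bad points of $\Gamma_0$ lie within sup-distance $8r$ of at most three points. Hence there is an $i$ such that all $y\in\Gamma_0$ with $\bigl||y|_\infty-\ell_i\bigr|\le5r$ are good. Let $\psi\in H^2(\Lambda_{3R})$ and $g=(-\Delta+V_{0,k+1}-z)\psi$. For these points $y$, screening gives
\begin{equation*}
\|\psi\|_{\Lambda_r(y)}\le2\varepsilon\|\psi\|_{\Lambda_{3r}(y)}+\varepsilon^{-1}\|g\|_{\Lambda_{3R}} .
\end{equation*}
Choose $\ell\in[\ell_i,\ell_i+1]$ with $\dist(z,\spec H_{0,R,\ell})\ge\varepsilon^{1/4}$, and let $S=\Lambda_\ell\setminus\Lambda_{\ell-1}$. Two successive applications of the last inequality give
\begin{equation*}
\|\psi\|_S\le C\varepsilon^2\|\psi\|_{\Lambda_{3R}}+C\varepsilon^{-1}\|g\|_{\Lambda_{3R}} .
\end{equation*}
Let $\omega$ be a smooth cutoff between $\Lambda_{\ell-2/3}$ and $\Lambda_{\ell-1/3}$. We bound $\nabla\psi$ on the support of $\nabla\omega$ by means of \eqref{eq:ims}, and obtain
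\begin{align*}
\|\psi\|_{\Lambda_R}\le\varepsilon^{-1/4}\|(H_{0,R,\ell}-z)\omega\psi\|&\le C\varepsilon^{-1/4}\bigl(\|\psi\|_S+\|g\|_{\Lambda_{3R}}\bigr)\\
&\le C\varepsilon^{7/4}\|\psi\|_{\Lambda_{3R}}+C\varepsilon^{-5/4}\|g\|_{\Lambda_{3R}} .
\end{align*}
The claim follows when $r_0$ is large.

Let now $x$ and $x'$ be $(k+1)$-separated. By independence and the induction hypothesis, the third condition fails at $x$ or $x'$, for some $z\in\mathcal R$, with probability at most $C\varepsilon^{1/5}$. The second fails with probability at most $C\varepsilon$. If both points are $z$-resonant, then $z$ is within $\varepsilon^{1/4}$ of one of the $O(R^d)$ eigenvalues below $b+1$ of the four operators $H_{x',R,\ell_i}$. We condition on these operators and apply Lemma \ref{lem:wegner} at $x$ with $\delta=2\varepsilon^{1/4}$. The probability of a common resonance is thus at most $CR^{3d+3}\varepsilon^{1/4}\le C\varepsilon^{1/5}$. The total is at most $C\varepsilon^{1/5}\le\varepsilon_{k+1}^{1/10}$.
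\end{proof}

We fix such $E_0$ and $r_0$. For $\lambda\in[0,E_0]$, let
\begin{equation*}
I_k(\lambda)=\{\lambda'\in[0,E_0],\ 0<|\lambda'-\lambda|\le\varepsilon_k^2\},\qquad T_k(\lambda)=\trace\bigl(\car_{\Lambda_{r_k^2}}\car_{I_k(\lambda)}(H_\xi)\car_{\Lambda_{r_k^2}}\bigr).
\end{equation*}

\begin{Lemma}\label{lem:pp}
Almost surely, the spectrum of $H_\xi$ in $[0,E_0]$ is pure point, and $T_k(\lambda)\to0$ as $k\to\infty$ for every eigenvalue $\lambda\in[0,E_0]$.
\end{Lemma}

\begin{proof}
Let $\mathcal G_k=\{x\in r_k\Z^d,\ 8r_k\le|x|_\infty\le2r_k^2\}$. The cubes $\Lambda_{r_k}(x)$, $x\in\mathcal G_k$, cover the shell $S_k=\Lambda_{r_k^2}\setminus\Lambda_{8r_k}$, and consecutive shells overlap. By \eqref{eq:screen}, \eqref{eq:msa} and the Borel--Cantelli lemma, the following holds almost surely for all large $k$. The origin and the points of $\mathcal G_k$ are $k$-screened. For each $\lambda\in[0,E_0]$, either the origin is $(k,\lambda)$-good or all the points of $\mathcal G_k$ are.

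For spectrally almost every $\lambda$, the equation $(-\Delta+V_\xi)\psi=\lambda\psi$ has a polynomially bounded solution $\psi\ne0$, see \cite{Si82}. Consider any $\lambda\in[0,E_0]$ with this property. If the origin were $(k,\lambda)$-good for infinitely many $k$, we would have $\|\psi\|_{\Lambda_{r_k}}\le\varepsilon_kr_k^C\to0$ along these $k$, which is absurd. So the points of $\mathcal G_k$ are $(k,\lambda)$-good for all large $k$. It follows that $\|\psi\|_{S_k}\le\varepsilon_kr_k^C$, hence $\psi\in L^2$. The spectrum is therefore pure point.

Let $\lambda\in[0,E_0]$ be an eigenvalue, let $j$ be large and let $k\ge j$. An eigenfunction $\psi'$ with eigenvalue in $I_k(\lambda)\subset I_j(\lambda)$ satisfies $\|\psi'\|_{\Lambda_{r_j}(x)}\le3\varepsilon_j\|\psi'\|_{\Lambda_{3r_j}(x)}$ for $x\in\mathcal G_j$. We sum the squares over $x$ and over an orthonormal basis of such eigenfunctions. By \eqref{eq:local}, for large $j_0$,
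\begin{equation*}
T_k(\lambda)\le\trace\bigl(\car_{\Lambda_{8r_{j_0}}}\car_{I_k(\lambda)}(H_\xi)\car_{\Lambda_{8r_{j_0}}}\bigr)+C\sum_{j\ge j_0}\varepsilon_j^2\,r_j^{2d}.
\end{equation*}
The first term tends to zero as $k\to\infty$, because the sets $I_k(\lambda)$ decrease to the empty set. The second tends to zero as $j_0\to\infty$.
\end{proof}

\subsection{The Poisson limit}

For an integer $L$, let $\xi_L$ be the $L\Z^d$-periodic extension of $\xi\cap[0,L[^d$, and let $H_L=-\Delta+V_{\xi_L}$ on the torus $\R^d/L\Z^d$. We study the point process
\begin{equation*}
\Xi_{E,L}=\sum_j\delta_{L^d(\lambda_j(H_L)-E)},
\end{equation*}
where the eigenvalues are repeated according to their multiplicity.

Fix $E\in\,]0,E_0[$ and a smooth function $f\ge0$ supported in $[-A,A]$. The function $f_L(\lambda)=f(L^d(\lambda-E))$ is supported in $J_L=[E-AL^{-d},E+AL^{-d}]$. Let $k=k(L)$ be the largest integer with $\varepsilon_k^2\ge|J_L|$. Then $k\to\infty$, and $r_k$ is bounded by a power of $\log L$. There is an integer $i$, depending only on $d$, such that $k'=k+i$ satisfies $\varepsilon_{k'}^{1/20}\le L^{-d^2-2d}$ for large $L$. For $x\in\Z^d$, we set
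\begin{equation*}
Y_x(H)=\trace(\chi_xf_L(H)\chi_x),\qquad Y_x^{\mathrm{loc}}=Y_x(-\Delta+V_{x,k'}),
\end{equation*}
the last operator acting on $\R^d$.

\begin{Lemma}\label{lem:locality}
For large $L$, if $\Lambda_{4r_{k'}}(x)\subset[0,L[^d$ and if $H$ is $H_\xi$ or $H_L$, then
\begin{equation*}
\E\bigl[|Y_x(H)-Y_x^{\mathrm{loc}}|\bigr]\le CL^{-2d}.
\end{equation*}
\end{Lemma}

\begin{proof}
Write $\varepsilon=\varepsilon_{k'}$ and $H'=-\Delta+V_{x,k'}$. The configuration $\xi_L$ has the same intensity as $\xi$, so \eqref{eq:screen} also holds with $V_{\xi_L}$ in place of $V_\xi$. By \eqref{eq:msa}, independence and stationarity, for a fixed $z\in\mathcal R$ the point $x$ is $(k',z)$-bad with probability at most $\varepsilon^{1/20}$. When $x$ is good and screened, we apply the definition to $\psi=(H-z)^{-1}\chi_xg-(H'-z)^{-1}\chi_xg$ and get $\|\chi_x\psi\|\le3\varepsilon\|g\|/|\Im z|$. Consequently,
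\begin{equation*}
\E\bigl[\|\chi_x((H-z)^{-1}-(H'-z)^{-1})\chi_x\|\bigr]\le C\varepsilon^{1/20}/|\Im z| .
\end{equation*}
By the Helffer--Sj\"ostrand formula, $f_L(H)=\int(H-z)^{-1}\mu_L(\mathrm{d}z)$, where $\mu_L$ is supported in $\mathcal R$ for large $L$. By scaling, $\int|\Im z|^{-1}|\mu_L|(\mathrm{d}z)$ does not depend on $L$. Hence $X=\chi_x(f_L(H)-f_L(H'))\chi_x$ satisfies $\E[\|X\|]\le C\varepsilon^{1/20}$.

Divide the unit cube into cubes of side $h=L^{-d}$, and let $\Pi$ be the orthogonal projection onto the functions which are constant on each of them. By Poincar\'e's inequality and the second bound in \eqref{eq:local}, $|\trace((1-\Pi)X(1-\Pi))|\le Ch^2$. Thus $|\trace X|\le h^{-d}\|X\|+Ch^2$, and we conclude by the choice of $k'$.
\end{proof}

We arrive at the main result of this section.

\begin{Theorem}\label{thm:poisson}
Let $d\ge2$, let $u$ satisfy Hypothesis \ref{hyp:u}, and let $\xi$ be a Poisson process of intensity $\rho>0$. There exists $E_0>0$ with the following properties.
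\begin{enumerate}[a)]
\item Almost surely, the spectrum of $H_\xi$ in $[0,E_0]$ is pure point and simple.
\item For almost every $E\in\,]0,E_0[$, we have $0<n(E)<\infty$, and $\Xi_{E,L}$ converges in distribution, as $L\to\infty$, to a Poisson process on $\R$ of intensity $n(E)$.
\end{enumerate}
Any prescribed value of $E_0$ is allowed if $\rho$ is large enough.
\end{Theorem}

\begin{proof}
We take $E_0$ from Lemma \ref{lem:msa}. Point a) follows from Lemma \ref{lem:pp} and Theorem \ref{thm:simple}. Let $\psi_\lambda$ be the normalized eigenfunction attached to an eigenvalue $\lambda\in[0,E_0]$ of $H_\xi$.

\emph{Step 1: choice of the energy.} We set
\begin{gather*}
\Omega_j(\lambda)=\sup_{k\ge j}\ \min\bigl(1,\ \|\psi_\lambda\|^2_{\R^d\setminus\Lambda_{r_k}}+T_k(\lambda)\bigr),\\
\nu_j(Z)=\E\Bigl[\sum_{\lambda\in Z}\|\chi_0\psi_\lambda\|^2\,\Omega_j(\lambda)\Bigr].
\end{gather*}
The measures $\nu_j$ on $[0,E_0]$ are bounded by $N$ and decrease with $j$. By Lemma \ref{lem:pp} and dominated convergence, their masses tend to zero. The derivatives $\nu_j'$ of their distribution functions therefore decrease to zero almost everywhere. We fix $E$ such that the distribution functions of $N$ and of all the $\nu_j$ are differentiable at $E$, with $\nu_j'(E)\to0$ and $n(E)>0$. In view of Lemma \ref{lem:positive}, almost every $E$ qualifies. For any continuous $g$ with compact support,
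\begin{equation}\label{eq:mean}
L^d\int g\bigl(L^d(\lambda-E)\bigr)\,N(\mathrm{d}\lambda)\longrightarrow n(E)\int g .
\end{equation}

\emph{Step 2: independent blocks.} Let $f$ be as above. The quantity $\int f\d\Xi_{E,L}$ is the sum of the $Y_x(H_L)$ over the $L^d$ integer points of the torus. These variables are nonnegative and have the same law. By Lemma \ref{lem:locality} and \eqref{eq:mean}, their mean is $O(L^{-d})$.

Let $\ell=\lceil r_k^{3/2}\rceil$ and $Q=[0,\ell[^d$. We have $r_{k'}=o(\ell)$ and $\ell=o(L)$. So we can place $M\sim(L/\ell)^d$ integer translates of $Q$ in $[0,L[^d$, at sup-distance at least $8r_{k'}$ from one another and from the boundary. The points $x$ outside these blocks contribute $o(1)$ in mean. Inside, we replace $Y_x(H_L)$ by $Y_x^{\mathrm{loc}}$, which makes the blocks independent and identically distributed. In the expectation for one block, we then replace $Y_x^{\mathrm{loc}}$ by $Y_x(H_\xi)$. According to Lemma \ref{lem:locality},
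\begin{equation}\label{eq:blocks}
\E\bigl[e^{-\int f\d\Xi_{E,L}}\bigr]=\bigl(\E[e^{-S}]\bigr)^M+o(1),\qquad S=\sum_{\lambda\in J_L}m_\lambda f_L(\lambda),
\end{equation}
where $m_\lambda=\|\psi_\lambda\|_Q^2$.

\emph{Step 3: one eigenvalue per block.} We compare $1-e^{-S}$ with
\begin{equation*}
S'=\sum_{\lambda\in J_L}m_\lambda\bigl(1-e^{-f_L(\lambda)}\bigr).
\end{equation*}
By stationarity and \eqref{eq:mean}, $M\,\E[S']\to n(E)\int(1-e^{-f})$. The function $\phi(s)=(1-e^{-s})/s$ is $1$-Lipschitz on $[0,\infty[$, with values in $[0,1]$. Hence
\begin{align*}
|1-e^{-S}-S'|&=\Bigl|\sum_{\lambda\in J_L}m_\lambda f_L(\lambda)\bigl(\phi(S)-\phi(f_L(\lambda))\bigr)\Bigr|\\
&\le C\sum_{x\in Q\cap\Z^d}\ \sum_{\lambda\in J_L}\|\chi_x\psi_\lambda\|^2\,\min\Bigl(1,\ 1-m_\lambda+\sum_{\lambda'\in J_L,\ \lambda'\ne\lambda}m_{\lambda'}\Bigr).
\end{align*}
It is here that simplicity is used: every eigenfunction of the basis other than $\psi_\lambda$ has an eigenvalue $\lambda'\ne\lambda$, and $J_L\setminus\{\lambda\}\subset I_k(\lambda)$.

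Except for a proportion $O(r_k/\ell)$ of the points $x\in Q\cap\Z^d$, we have $\Lambda_{r_k}(x)\subset Q\subset\Lambda_{r_k^2}(x)$. For such an $x$ and for $k\ge j$, the minimum above is at most $\Omega_j(\lambda)$, computed for the configuration $\xi-x$. By stationarity,
\begin{equation*}
M\,\E\bigl[|1-e^{-S}-S'|\bigr]\le CL^d\Bigl(\nu_j(J_L)+\frac{r_k}{\ell}\,N(J_L)\Bigr).
\end{equation*}
As $L\to\infty$, the right-hand side tends to $2AC\nu_j'(E)$, which is arbitrarily small. So $M\,\E[1-e^{-S}]\to n(E)\int(1-e^{-f})$, and \eqref{eq:blocks} becomes
\begin{equation*}
\E\bigl[e^{-\int f\d\Xi_{E,L}}\bigr]\longrightarrow\exp\Bigl(-n(E)\int(1-e^{-f})\Bigr).
\end{equation*}
This is the Laplace transform of the announced Poisson process. Convergence for all smooth, compactly supported $f\ge0$ implies convergence in distribution.
\end{proof}

\begin{Remark}
The position of the energy interval matters only in the proof of \eqref{eq:msa} for $k=0$. Theorem \ref{thm:poisson} holds on any interval of positive energies for which this initial estimate is available at a large enough scale.
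\end{Remark}

\subsection{Consequences}

The energies left out in Theorem \ref{thm:poisson} carry no states. Indeed, by the second assertion of Theorem \ref{thm:simple} and Lemma \ref{lem:pp}, a negligible subset of $[0,E_0]$ almost surely has zero spectral projection. Together with Lemma \ref{lem:positive}, this shows that $N$ is equivalent to the Lebesgue measure on $[0,E_0]$. We also obtain the absence of level repulsion in its usual form.

\begin{Corollary}
Under the assumptions of Theorem \ref{thm:poisson}, let $\lambda_1^+\le\lambda_2^+\le\dots$ be the eigenvalues of $H_L$ above $E$, and let $\lambda_0^+=E$. For almost every $E\in\,]0,E_0[$ and every $p$, the gaps $n(E)L^d(\lambda_j^+-\lambda_{j-1}^+)$, $1\le j\le p$, converge jointly in distribution to independent exponential variables of mean one.
\end{Corollary}

\begin{proof}
The first $p$ positive atoms are continuous functions of a configuration, for the vague topology, at almost every realization of the limiting Poisson process.
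\end{proof}

\end{document}
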